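\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\de{\partial}
\def\deb{\bar\partial}
\def\zz{\langle z\rangle}
\def\xx{\langle x\rangle}
\def\nor{\mathbf n}
\def\st#1{\medskip\noindent{\bf #1}}
\def\pf{\medskip\noindent\emph{Proof:} }

\begin{document}
\title{On the Uniqueness of Finite Order Structures on Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Let $X\subset\C^N$ be a smooth affine variety of dimension $n\ge1$. By Grauert's theorem \cite{grauert}, the holomorphic and the topological classifications of vector bundles on $X$ coincide. Griffiths \cite{griffiths} proposed that functions of finite order should be enough for this, and the theory was developed by Cornalba and Griffiths \cite{cg}.

Put $\zz=2+|z|$. A Hermitian holomorphic bundle has \emph{finite order} if its curvature, measured with the Euclidean metric, is bounded by $\zz^C$ for some $C$. A holomorphic section or morphism has \emph{finite order} if its norm is at most $\exp\zz^C$. An \emph{isomorphism of finite order} is required to have an inverse of finite order. On a special affine variety these are the notions of \cite{cg} and \cite{maican}, because the metric and the exhaustion used there agree with ours up to powers of $\zz$. The Oka principle with growth conditions, stated as Question (4.3) in Maican's paper \cite{maican}, asks whether the forgetful map
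\begin{equation*}\tag{$*$}
\mathrm{Vect}^r_{\mathrm{f.o.}}(X)\longrightarrow \mathrm{Vect}^r_{\mathrm{hol}}(X)=\mathrm{Vect}^r_{\mathrm{top}}(X)
\end{equation*}
is bijective.

Cornalba and Griffiths proved this for $r=1$. In higher rank, the vanishing theorems of \cite{cg} and \cite{maican} supply many sections of finite order, but they do not prevent the determinant of $r$ sections from vanishing. Over the disc, frames with bounds were obtained from curvature estimates by Berndtsson and Rosay \cite{br}. We know of no earlier uniqueness theorem for $r\ge2$ and $n\ge2$, even on $\C^n$. At (6.4) we prove the following, with no restriction on rank or dimension.

\st{Theorem 1:} \emph{Let $E$ be a Hermitian holomorphic vector bundle of finite order on a smooth affine variety. Every continuous frame of $E$ is homotopic to a holomorphic frame which, together with its dual frame, has finite order. In particular, $E$ is trivial in the finite order category if and only if it is topologically trivial.}

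\medskip
At (7.3) we treat arbitrary topological types.

\st{Theorem 2:} \emph{Let $E$ and $E'$ be Hermitian holomorphic bundles of finite order and rank $r$ on a smooth affine variety of dimension $n$. If they are topologically isomorphic, there is an isomorphism of finite order
$$E\oplus\O^q\simeq E'\oplus\O^q,\qquad q=\max(0,\,n+1-r).$$
In particular, $(*)$ is injective for $r>n$.}

\medskip
Thus $(*)$ is bijective in every rank on $\C^n$, and on every contractible smooth affine variety. It is also bijective for $r>n$ on special affine varieties of dimension $n\le3$, where each bundle is topologically the sum of a line bundle and a trivial bundle. We do not settle the whole question. Injectivity over non-trivial topological types with $2\le r\le n$ is obtained only after stabilization, and we prove nothing new about surjectivity.

The usual proofs of Grauert's theorem cut a homotopy into small steps and apply Runge's theorem to each. A matrix of size $e^T$ may need about $e^T$ steps, and the resulting bound is doubly exponential. We replace this by a bounded number of operations, each of which turns $e^T$ into $\exp T^C$.

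In \S1 we fix the conventions for such estimates. In \S2 we prove a Runge theorem for maps to $SL_r(\C)$ with polynomial bounds on the degree. In \S3 we deduce a version of Cartan's lemma with bounds. Both results concern convex sets. In \S4 we resolve the group of maps $X\to SL_r(\C)$ by groups to which they apply, and in \S5 we use this resolution to turn a continuous family of local frames into a global holomorphic frame. The two theorems are deduced in \S6 and \S7.

Several ideas are borrowed. Polynomial approximation without bounds is known, see \cite{forstneric}. The passage from a circle to a disc in (2.3) is modelled on Suslin's $K_1$-analogue of Horrocks' theorem \cite{suslin}, and denominators are cleared as in Quillen's patching argument \cite{quillen}. The choice of a circle in (2.4) comes from the Weierstrass polydiscs of Binyamini and Novikov \cite{bn}, \cite[\S3]{binyamini}. In \S4 we use the Moore complex of a simplicial group \cite{may}. The induction over slices in \S5 follows Cartan \cite{cartan}, and our soft sections are a quantitative form of Gromov's families of local solutions \cite{gromov}. The cancellation in \S7 is Bass's argument \cite{bass} with estimates.

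\section{Preliminaries}

We use the maximum norm $|\cdot|$ on $\C^d$, and write $\|\cdot\|$ for the Euclidean norm. The open $\delta$-neighbourhood of a set $K$ is $K^\delta$. We put $G=SL_r(\C)$. For a matrix $A$ near the identity we put $\nor(A)=(\det A)^{-1/r}A\in G$.

\st{(1.1) Convention:} Estimates are expressed through a parameter $T\ge2$. A number is \emph{polynomially bounded} if its modulus is at most $T^C$, and \emph{moderate} if its modulus is at most $\exp T^C$. A \emph{margin} is a number in $[T^{-C},1]$. A \emph{moderate map on $K$} is a holomorphic map with a moderate bound on $K^\delta$, for some margin $\delta$. A \emph{block} is a product of closed discs and segments, possibly reduced to points, contained in $\{|z|\le T^C\}$.

We call $C$ the \emph{exponent}. Every statement using these words asserts that the exponents in the conclusion are bounded in terms of the exponents in the hypothesis and of the fixed data, namely $X$, $r$ and the dimensions of the blocks. They do not depend on $T$. Objects in a family are understood to have a common exponent.

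Some proofs contain an accuracy parameter $M$, which is polynomially bounded and is chosen last. We write $f\approx g$ if $|f-g|$ is at most $e^{-M}$ times a moderate number independent of $M$.

\st{(1.2) Lemma:} \emph{Let $u$ be a moderate function on a block $K$, with margin $\delta$. There is a polynomial of polynomially bounded degree, with moderate coefficients, which differs from $u$ by at most $e^{-M}$ on $K^{\delta/2}$.}

\pf Write Cauchy's formula over the product of the boundaries of the sets $L^{3\delta/4}$, where $L$ runs over the factors of $K$. Let $\zeta$ lie on such a boundary. By convexity, $L^{\delta/2}$ lies in a disc with polynomially bounded centre $c$ and radius $(1-T^{-C})|\zeta-c|$. Expand the Cauchy kernel as a geometric series about $c$ and truncate. \qed

\medskip
We shall use two kinds of coverings $\{\Omega_j\}$ of a plane domain.
\begin{enumerate}
\item[(a)] $\Omega_1=\{\rho_1<|w|<\rho_3\}$ and $\Omega_2=\{|w|<\rho_2\}$, where $\rho_2-\rho_1$ is a margin, $\rho_2\le2$ and $\rho_2<\rho_3\le\infty$.
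\item[(b)] $\Omega_j=\Omega\cap\{c_{j-1}-\delta<\mathrm{Re}\,w<c_j+\delta\}$ for $1\le j\le p+1$. Here $\Omega$ is open with polynomially bounded diameter, $\delta$ is a margin, $c_j-c_{j-1}\ge4\delta$, $c_0=-\infty$ and $c_{p+1}=\infty$.
\end{enumerate}
In both cases the Cousin problem $u_j=v_{j+1}-v_j$ is solved, in bounded holomorphic functions, by a linear operator $S$ of polynomially bounded norm. In case (a) we use the Laurent decomposition, with $v_1(\infty)=0$. In case (b) we use a partition of unity in $\mathrm{Re}\,w$ and the Cauchy transform over $\Omega$. Holomorphic dependence on parameters is preserved, here and in the next lemma.

\st{(1.3) Lemma:} \emph{Let $m_J$ be a fixed number of polynomially bounded holomorphic functions on $\bigcup\Omega_j$. Let $\epsilon_j=1+\sum_J m_Je_{j,J}$ be holomorphic maps $\Omega_j\cap\Omega_{j+1}\to G$, with $e_{j,J}$ holomorphic and $|e_{j,J}|\le\theta$. If $\theta$ is below a suitable margin, then
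$$\epsilon_j=\alpha_j^{-1}\alpha_{j+1},\qquad \alpha_j=\nor\Big(1+\sum_J m_Ja_{j,J}\Big),$$
where $a_{j,J}$ is holomorphic on $\Omega_j$ and $|a_{j,J}|\le T^C\theta$.}

\pf A Neumann series solves the linear system
$$(a_{j,J})_j=S\Big(\big((1+\textstyle\sum_I m_Ia_{j,I})\,e_{j,J}\big)_j\Big).$$
The matrices $A_j=1+\sum m_Ja_{j,J}$ satisfy $A_j\epsilon_j=A_{j+1}$. Their determinants agree on the overlaps, so we may apply $\nor$. \qed

\medskip
Except in \S4 we take a single $m_J$, equal to $1$. In case (a) with $\rho_3=\infty$ we then have $\alpha_1(\infty)=1$.

We turn to the geometry of $X$. By the Nullstellensatz and the inverse function theorem, each $x\in X$ is the centre of a coordinate ball of radius $\xx^{-C}$ on which the Euclidean metric is uniformly comparable to the coordinate metric. The curvature and the volume of $X$ grow polynomially. Hence, if $E$ has finite order, the weight $\exp(-(1+\|z\|^2)^b)$ makes $E\otimes K_X^{-1}$ uniformly Nakano positive for large $b$. We use H\"ormander's theorem in the following form, see \cite{demailly}.

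\st{(1.4) Theorem:} \emph{Let $F$ be a Hermitian holomorphic bundle on a Stein K\"ahler manifold of dimension $n$, with Nakano curvature bounded below by a positive continuous function $c$. Every $\deb$-closed $F$-valued $(n,1)$-form $v$ with $\int|v|^2/c<\infty$ equals $\deb u$ for some $u$ with $\int|u|^2\le\int|v|^2/c$. A further plurisubharmonic weight may be inserted in the integrals.}

\st{(1.5) Lemma:} \emph{Let $E$ have finite order and let $\varepsilon>0$. There is $C$ such that, on the coordinate ball of radius $\xx^{-C}$ about any $x\in X$, the bundle $E$ has a holomorphic frame within $\varepsilon$ of a radially parallel unitary frame.}

\pf Let $(s_i)$ be the unitary frame, and rescale the ball to radius $1$. For large $C$, the curvature and the connection matrix are bounded by an arbitrarily small constant $\theta$. By (1.4), with a Gaussian weight, we solve $\deb v_i=\deb s_i$ with $L^2$-norm $O(\theta)$. The interior estimate for $\deb$ with a bounded term of order zero gives $|v_i|=O(\theta)$ on the ball of radius $1/2$. Take the frame $(s_i-v_i)$. \qed

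\section{Approximation by Polynomial Maps}

\st{(2.1) Definition:} A map $f$ with values in $G$ is \emph{tame} on a compact set $K$ if $f=P\circ\lambda$ on $K^\delta$ for some margin $\delta$, where
\begin{enumerate}
\item[(i)] $\lambda$ is a moderate map to $\C^\Lambda$, with $\Lambda$ polynomially bounded;
\item[(ii)] $P:\C^\Lambda\to G$ is a polynomial map with $P(0)=1$, polynomially bounded degree and moderate coefficients.
\end{enumerate}

\st{(2.2) Remark:} Inverses of tame maps are tame, and so are products of polynomially many tame maps. Tameness is preserved by a holomorphic substitution with values in $K^\delta$.

Let $(N_i)$ be a basis of the Lie algebra of $G$ consisting of nilpotent matrices. The polynomial map $P_0(\lambda)=\prod\exp(\lambda_iN_i)$ is invertible near $0$. So every holomorphic map to $G$ which stays within a certain fixed distance of $1$ is tame. By the polar decomposition, a moderate constant in $G$ is a product of polynomially many such maps, so it is tame too.

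\medskip
We shall prove that every moderate map on a block is tame. The first step fills in a circle. Let $\Delta$ be the closed unit disc.

\st{(2.3) Lemma:} \emph{Let $K$ be a block and let $f:K\times\Delta\to G$ be moderate. If $f$ is tame on $K\times\de\Delta$ and $f(\cdot,0)$ is tame on $K$, then $f$ is tame on $K\times\Delta$.}

\pf Write $f=P\circ\lambda$ near $K\times\de\Delta$. For a vector of indeterminates $c=(c_l)_{|l|\le p}$ put
$$W(c,w)=P\Big(\sum c_lw^l\Big).$$
Choose a polynomially bounded $\kappa$ such that $W$ and $W^{-1}$ involve only the powers $w^l$ with $|l|\le\kappa$. Let $c(z)$ consist of the Laurent coefficients of $\lambda(z,\cdot)$. For a polynomially bounded $p$ we have $W(c(z),w)^{-1}f(z,w)\approx1$ near $K\times\de\Delta$.

By (1.3), $W^{-1}f=\beta^{-1}\alpha$ with both factors close to $1$. Here $\alpha$ is holomorphic inside the circle, $\beta$ is holomorphic outside, and $\beta(\infty)=1$. Therefore
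$$q=\alpha f^{-1}=\beta W^{-1}$$
is a polynomial in $w$ of degree at most $\kappa$. It satisfies $\det q=1$ and $[qW]_+=1$, where $[\ ]_+$ denotes the polynomial part of a Laurent series.

Consider the linear map $\mathcal L(c):u\mapsto[uW(c,\cdot)]_+$, from matrix polynomials of degree at most $\kappa$ to those of degree at most $2\kappa$. At $c=c(z)$ we have
$$\big[[uW]_+\beta^{-1}\big]_+=[uW\beta^{-1}]_+=uq^{-1}.$$
So $v\mapsto[v\beta^{-1}]_+\,q$, truncated in degree $\kappa$, is a left inverse $R(z)$ of $\mathcal L(c(z))$. It is holomorphic and moderate in $z$.

Now let $R$ be a matrix of indeterminates as well, and put
$$\tau=\det(R\mathcal L(c)),\qquad Q(c,R;\cdot)=(R\mathcal L(c))^{-1}R(1).$$
Then $\tau Q$ is a polynomial in $(c,R,w)$ with polynomially bounded degree and moderate coefficients. At $(c(z),R(z))$ we have $\tau=1$ and $Q=q$.

We claim that $\det Q=1$ identically. Fix $z$ and let $(c,R)$ be near $(c(z),R(z))$. Then $W(c,\cdot)^{-1}f(z,\cdot)$ is still close to $1$. The factorization above gives a solution of $\mathcal L(c)u=1$ with $\det u=1$, and this solution must be $Q$. So the claim holds on an open set, hence everywhere.

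It follows that $\tau^{r-1}Q^{-1}$ is a polynomial. Therefore
$$Q(\tau^rw)^{-1}Q(0)=1+\big(Q(\tau^rw)^{-1}-Q(0)^{-1}\big)Q(0)$$
is a polynomial map of $(c,R,w)$ to $G$ satisfying (2.1)(ii). Substituting $c(z)$ and $R(z)$ shows that $q(z,w)^{-1}q(z,0)$ is tame. Finally,
$$f(z,w)=q(z,w)^{-1}q(z,0)\cdot f(z,0)\cdot\alpha(z,0)^{-1}\alpha(z,w)$$
is a product of tame maps. \qed

\st{(2.4) Lemma:} \emph{A moderate map to $G$ on a point of $\C^d$ is tame on that point.}

\pf We use induction on $d$, the case $d=0$ being (2.2). After rescaling and multiplying by a constant, we may assume that $f$ is defined on the Euclidean unit ball and that $f(0)=1$. Let $h$ be the product of the leading principal minors of $f$. Then $h(0)=1$ and $\log|h|\le A$, with $A\ge1$ polynomially bounded.

By Jensen's formula, the zero set $Z$ of $h$ has area $O(A)$ in the ball of radius $3/4$. Let $\eta$ be small. By Lelong's lower bound for the area of $Z$ in a ball centred on $Z$, the points of the ball of radius $1/2$ lying within $2\eta$ of $Z$ fill a volume $O(A\eta^2)$.

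Consider the circles $\{e^{i\theta}v\}$ with $1/4<\|v\|<1/2$. If such a circle comes within $\eta$ of $Z$, it stays within $2\eta$ of $Z$ for a $\theta$-interval of length $\eta$. By Fubini's theorem these $v$ fill a volume $O(A\eta)$. So, taking for $\eta$ a small constant times $1/A$, we find a circle whose $\eta$-neighbourhood misses $Z$.

On this neighbourhood $A-\log|h|$ is harmonic and non-negative. Its mean over the circle is at most $A$, since $\log|h|$ is plurisubharmonic and vanishes at $0$. Thus each arc of angle $\eta/2$ contains a point where it is at most $4\pi A/\eta$. By Harnack's inequality it is $O(A/\eta)$ on the $\eta/4$-neighbourhood of the circle. So $1/h$ is moderate there.

On this set, Gaussian elimination writes $f$ as a product of two unipotent triangular matrices and a diagonal one, all moderate. The diagonal factor is a product of elementary matrices with moderate entries, by the identity
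$$\mathrm{diag}(u,u^{-1})=e_{12}(u)\,e_{21}(-u^{-1})\,e_{12}(u-1)\,e_{21}(1)\,e_{12}(-1).$$
So $f$ is tame on the circle. Use coordinates $z=z'+wv$ with $z'\perp v$. The restriction of $f$ to $w=0$ is tame on $\{z'=0\}$ by induction, and (2.3) finishes the proof. \qed

\medskip
Along a real curve there are holomorphic partitions of unity, up to very small errors. They allow us to pass from points to curves.

\st{(2.5) Lemma:} \emph{Let $K\times L$ be a block, with $L\subset\C$. Let $\Sigma=L$ if $L$ is a segment, and $\Sigma=\de L$ if $L$ is a disc. If a moderate map $f:K\times L\to G$ is tame on $K\times\{c\}$ for all $c\in L$, then it is tame on $K\times\Sigma$.}

\pf Let $0$ be the centre of $L$, let $\delta$ be a common margin in the hypotheses, and put $\eta=\delta/100$. We may assume that $L$ has diameter at least $\delta$. Let $\theta$ be the complexified arclength on $\Sigma$. For an arc $J$ put
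$$\psi_J(\theta)=\frac A{\sqrt\pi}\int_Je^{-A^2(\theta-\theta')^2}d\theta'.$$
On a circle we integrate over the whole periodic preimage of $J$. On a segment we prolong to infinity an arc which contains an endpoint. We take $A$ large and polynomially bounded, and work within distance $\min(\eta,1/A)/10$ of $\Sigma$. There $|\psi_J|\le2$. Moreover $\psi_J\approx0$ if $\mathrm{Re}\,\theta$ is at distance at least $\eta$ from $J$, and $\psi_J\approx1$ if it is at distance at least $\eta$ from the complement of $J$.

Cut $\Sigma$ into polynomially many consecutive arcs $J_i$ of length at most $\eta$. Then $\sum\psi_{J_i}=1$. Fix a polynomially bounded integer $p\ge2\sup|w|/\eta$. The functions
$$\frac wp\,(l+\psi_{J_1}+\dots+\psi_{J_i}),\qquad 0\le l<p,\quad i\ge0,$$
form a sequence leading from $0$ to $w$. Let $g$ and $g'=g+w\psi_{J_i}/p$ be consecutive terms. Since $f(\cdot,0)$ is tame, it suffices to show that $f(z,g')f(z,g)^{-1}$ is tame.

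Choose $w_i\in J_i$ and put $c=lw_i/p\in L$. Let $J'$ be the $2\eta$-neighbourhood of $J_i$ in $\Sigma$, and put
$$a=c+\psi_{J'}\,(g-c),\qquad b=a+g'-g.$$
Within distance $3\eta$ of $J_i$ we have $|g-c|\le6\eta$, and elsewhere $\psi_{J'}\approx0$. So $a$ and $b$ stay within $\delta/2$ of $c$, and $f(z,b)f(z,a)^{-1}$ is tame. Within distance $\eta$ of $J_i$ we have $a\approx g$ and $b\approx g'$. Elsewhere $a\approx b$ and $g\approx g'$. In both cases
$$f(z,g')f(z,g)^{-1}\approx f(z,b)f(z,a)^{-1},$$
and we conclude by (2.2). \qed

\st{(2.6) Theorem:} \emph{Every moderate map $f$ from a block $K\subset\C^d$ to $G$ is tame. Consequently, there is a polynomial map $F:\C^d\to G$, with polynomially bounded degree and moderate coefficients, such that $|f^{-1}F-1|\le e^{-M}$ on $K^\delta$. The margin $\delta$ does not depend on $M$.}

\pf We use induction on the number of factors of $K$ which are not points. The initial case is (2.4). A segment is added by (2.5). A disc is added by (2.5) followed by (2.3), unless its radius is less than half the margin at its centre, in which case there is nothing to do. For the second assertion write $f=P\circ\lambda$ and apply (1.2) to $\lambda$. \qed

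\section{Cartan's Lemma with Bounds}

Let $K\times L$ be a block, with $L$ a disc or a horizontal segment in the $w$-plane. Let $c_1<\dots<c_p$ be points of $\mathrm{Re}\,L$ whose common spacing $\eta$ is a margin. The slices $\ell_j=L\cap\{\mathrm{Re}\,w=c_j\}$ cut $L$ into closed slabs $L_1,\dots,L_{p+1}$. Gluing the slabs one at a time would raise the exponent $p$ times. We glue them all at once by allowing poles, which we then remove.

\st{(3.1) Proposition:} \emph{Let $\gamma_j:K\times\ell_j\to G$ be moderate. There are moderate maps $A_j:K\times L_j\to G$ with $\gamma_j=A_jA_{j+1}^{-1}$.}

\emph{Suppose that $K$ has among its factors polydiscs centred at $0$, with vector coordinates $t_0,\dots,t_k$, and that $\gamma_j=1$ whenever some $t_i=0$. Then the $A_j$ can be chosen with the same property.}

\pf By (2.6), $\gamma_j=P_j\circ\lambda_j$. Use the covering (b) of $\Omega=L^\delta$, with parameters in $K^\delta$. If the margin $\delta$ is small enough, (1.2) gives polynomials $\tilde\lambda_j\approx\lambda_j$ on the $j$-th overlap $\Omega_j\cap\Omega_{j+1}$. Put
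$$\omega_j=1+e^{-A(w-c_j+\eta/2)},\qquad\omega=\omega_1\cdots\omega_p.$$
For a large, polynomially bounded $A$ we have $|\omega_j|\ge1/2$ on every overlap. We also have $\tilde\lambda_j/\omega_j\approx\lambda_j$ on the $j$-th overlap, and $\tilde\lambda_j/\omega_j\approx0$ on the preceding one.

Put $\beta_j=P_j(\tilde\lambda_j/\omega_j)$ and $\beta_{p+1}=1$. Then $\beta_j^{-1}\gamma_j\beta_{j+1}\approx1$ on the $j$-th overlap, and (1.3) writes this map as $\alpha_j^{-1}\alpha_{j+1}$. Let $P$ be the product $P_1\cdots P_pP_0$, each factor having its own variables. Then $\beta_j\alpha_j^{-1}=P(\nu_j)$, where $\omega\nu_j$ is holomorphic and moderate on $\Omega_j$. We have
$$\gamma_j=P(\nu_j)P(\nu_{j+1})^{-1}.$$

Put $\kappa=r\deg P$. Since $1/\omega$ is moderate on the overlaps, there are moderate holomorphic $u_j$ with $(\nu_{j+1}-\nu_j)/\omega^\kappa=u_{j+1}-u_j$. The maps $\nu_j-\omega^\kappa u_j$ glue to a meromorphic map $\nu$, and $\omega\nu$ is holomorphic and moderate. Put
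$$A_j=P(\nu_j)P(\nu)^{-1}=1+\big(P(\nu+\omega^\kappa u_j)-P(\nu)\big)P(\nu)^{-1}.$$
The last term is a polynomial of degree at most $\kappa$ in $\nu$ and $\omega^\kappa u_j$, and each of its monomials contains a component of $\omega^\kappa u_j$. So it is a polynomial in $\omega$, $\omega\nu$ and $u_j$. Hence $A_j$ is holomorphic and moderate, and $A_jA_{j+1}^{-1}=\gamma_j$.

In the second situation the restrictions $A_j|_{t_i=0}$ agree on the overlaps. We replace $A_j$ by $A_j\,(A_j|_{t_i=0})^{-1}$, successively for $i=0,\dots,k$. \qed

\section{A Resolution of the Group of Maps from $X$ to $G$}

In this section and the next we assume that $X=\{\mu=0\}$, where $\mu:\C^N\to\C^m$ is a polynomial map of rank $m\ge1$ at every point of $X$. The general case is reduced to this one at (6.1). For $k\ge-1$ put
$$Z_k=\{(z,t_0,\dots,t_k)\in\C^N\times(\C^m)^{k+1}:\ t_0+\dots+t_k=\mu(z)\}.$$
Thus $Z_{-1}=X$ and $Z_0=\C^N$. Each \emph{face} $\{t_i=0\}$ is a copy of $Z_{k-1}$. The components of $t_i$ are written $t_{i,l}$. The degree $k$ is counted among the fixed data.

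\st{(4.1) Definition:} Let $B\subset\C^N$ be compact. A \emph{$k$-chain} on $B$ of \emph{range} $\rho$ is a holomorphic map
$$\Gamma:\{(z,t)\in Z_k:\ z\in B^\delta,\ |t_i|<\rho\text{ for all }i\}\longrightarrow G,$$
with a moderate bound and a margin $\delta$, which equals $1$ on the faces $t_0=0,\dots,t_{k-1}=0$. For $k\ge0$ its \emph{boundary} $\de\Gamma$ is its restriction to $t_k=0$. A \emph{cycle} is a chain which equals $1$ on all faces.

\medskip
The map $\de$ is a homomorphism, and boundaries are cycles. Every $(-1)$-chain is a cycle, and the boundary of a $0$-chain is its restriction to $X$. For $k\ge0$ we call $(z,t_0,\dots,t_{k-1})$ the \emph{free coordinates} on $Z_k$. In these coordinates the conditions defining a chain do not involve $\mu$, so (3.1) applies to chains.

Ranges are polynomially bounded and are at least $C_0(1+\sup_{B^1}|\mu|)$, for a large constant $C_0$. Chains of degree $-1$ or $0$ have every such range. Each construction below divides the range by a constant depending only on $k$, $m$ and $N$, and the number of successive constructions is bounded in terms of $N$. So it suffices to start with a large enough $C_0$, and we omit ranges from the statements.

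We need two operations on homotopies. First, let $H_s$ be a holomorphic family of maps to $G$, defined for $s\in[0,1]^\delta$, with $H_0=1$. For an integer $p>1/\delta$ put
\begin{equation*}\tag{4.2}
\widehat H_s=\prod_{l=p-1}^{0}H_{(l+s)/p}\,H_{l/p}^{-1},
\end{equation*}
with $l$ decreasing from left to right. This family is defined for $|s|<p\delta$. It satisfies $\widehat H_0=1$ and $\widehat H_1=H_1$. It is moderate if $H$ is moderate and $p$ is polynomially bounded.

Secondly, suppose that $H_s(t_0,\dots,t_k)=1$ whenever $s=0$ or some $t_i=0$. Fix $j$, and put $\sigma=t_0+\dots+t_{k+1}$. Where $\sigma_j\ne0$, define $s_i=(t_{0,j}+\dots+t_{i,j})/\sigma_j$ and
\begin{equation*}\tag{4.3}
\Pi_jH(t_0,\dots,t_{k+1})=\prod_{i=0}^kH_{s_i}(t_0,\dots,t_i+t_{i+1},\dots,t_{k+1})^{(-1)^{k-i}}.
\end{equation*}
On $t_0=0$ all factors are $1$. On $t_l=0$, for $1\le l\le k$, the factors $i=l-1$ and $i=l$ cancel, and the others are $1$. On $t_{k+1}=0$ the product is $H_1$.

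\st{(4.4) Proposition:} \emph{Let $z_0\in\C^N$ be polynomially bounded, let $Y$ be a block and let $y_0\in Y$. Let $D(y)$ be a $k$-cycle on $\{z_0\}$ depending holomorphically and moderately on $y\in Y$, with $D(y_0)=1$. Then $D(y)=\de\Gamma(y)$ for a $(k+1)$-chain on $\{z_0\}$ depending on $y$ in the same way.}

\pf The proof depends on the size of $\mu(z_0)$.

\smallskip
\emph{Away from $X$.} Suppose that $|\mu_j(z_0)|$ is bounded below by a margin for some $j$. The same then holds near $z_0$. If $k=-1$ we take $\Gamma=1$. If $k\ge0$, put $H_s=D(y_0+s(y-y_0))$. The $s_i$ in (4.3) are polynomially bounded, so we may take $\Gamma=\Pi_j\widehat H$ with a polynomially bounded $p$.

\smallskip
\emph{Near $X$.} We may now suppose that $|\mu(z_0)|$ is smaller than a margin of our choice. The components of $\mu$ and the maximal minors of $d\mu$ have no common zero. By the Nullstellensatz, one of these minors is bounded below at $z_0$ by a margin. So $\mu$ and $N-m$ of the components of $z-z_0$ form a chart. If $|\mu(z_0)|$ is small enough, its image contains a polydisc about $0$, whose radius $\delta$ is a margin, over which $D$ is defined.

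Let $x$ denote these $N-m$ coordinates together with $y$. It varies in a neighbourhood of the block $\{0\}\times Y$, whose margin we shrink freely. If $k=-1$, we extend $D$ independently of $\mu$. If $k\ge0$, then $D$ is a function of $x$ and $t=(t_0,\dots,t_k)$. Put $\sigma=t_0+\dots+t_k$ and
$$U_j(\rho,\delta)=\{t:\ |t_i|<\rho\text{ for all }i,\ \ |\sigma_l|<\delta\text{ for }l\ge j\}.$$
Thus $D$ is defined on $U_1(\rho,\delta)$, while $U_{m+1}$ is a polydisc. Let $m_J$ run over the monomials $t_{0,l_0}t_{1,l_1}\cdots t_{k,l_k}$. They vanish on all faces.

\smallskip
\emph{Claim. Let $D$ be moderate on $U_j(\rho,\delta)$ and equal to $1$ on all faces. There is $c>0$, depending only on $k$ and $m$, such that
$$D=D'\cdot\nor\Big(1+\sum m_Ja_J\Big)\quad\text{on }U_j(c\rho,c\delta).$$
Here the $a_J\approx0$ are holomorphic, and $D'$ is moderate on $U_{j+1}(c\rho,c\delta)$ and equals $1$ on all faces.}

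\smallskip
In the proof of the claim, $c$ decreases finitely many times. We use the linear coordinates
\begin{equation*}\tag{4.5}
t_1,\dots,t_k,\qquad t_{0,l}\ \ (l<j),\qquad\sigma_l\ \ (l\ge j).
\end{equation*}
In these coordinates there is a closed polydisc which contains $U_j(c\rho,\delta/2)$ and lies, with a margin, in $U_j(\rho,\delta)$. By (2.6) there is a polynomial map $F(x,t)$ to $G$ with $F\approx D$ on $U_j(c\rho,\delta/2)$.

We first correct $F$ on all faces but the last. Let $\pi_i$ replace $(t_i,t_{i+1})$ by $(0,t_i+t_{i+1})$. It is a retraction onto the $i$-th face, and it preserves $\sigma$ and the earlier faces. Replace $F$ by $F\,(F\circ\pi_i)^{-1}$, successively for $i=0,\dots,k-1$. Then $F=1$ on these faces. Since $D\circ\pi_i=1$, we still have $F\approx D$.

Let $\epsilon$ be the restriction of $F$ to $t_k=0$. It is a polynomial map, and $\epsilon\approx1$ on the last face of $U_j(c\rho,\delta/2)$. If $k=0$, put $W=F\epsilon^{-1}$. If $k\ge1$, put
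$$H_s=\epsilon(x,st_0,\dots,st_{k-1}),\qquad W=F\,(\Pi_j\widehat H)^{-1},$$
taking in (4.2) a polynomially bounded $p\ge8(k+1)\rho/\delta$ independent of $M$. In both cases $W$ is a polynomial in $x$, $t$ and $1/\sigma_j$, and $W=1$ on all faces. Consider the set
$$V=U_j(c\rho,\delta/4)\cap\{|\sigma_j|>\delta/8\}.$$
On $V$ we have $|s_i|\le p$, so only the $H_s$ with $|s|\le2$ occur in $\Pi_j\widehat H$. Each of these factors is $\approx1$. Hence $e=W^{-1}D-1\approx0$ on $V$, and $e$ vanishes on all faces.

Next we divide $e$ by the monomials. Fix $i$. Keeping $\sigma$ fixed, expand $e$ as a power series in the vectors $t_l$ with $l\ne i$, on a polydisc of radius proportional to $\rho$. Every term contains a component of each of these vectors. Group the terms accordingly, multiply by $t_{i,j}/\sigma_j$, and sum over $i$. Since $\sum_it_{i,j}/\sigma_j=1$, Cauchy's estimates give
$$e=\sum m_Je_J,\qquad e_J\approx0,$$
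on $V$, with a smaller $c$.

Apply (1.3) in the variable $\sigma_j$, with
$$\Omega_1=\{\delta/8<|\sigma_j|<(k+1)\rho\},\qquad\Omega_2=\{|\sigma_j|<\delta/4\}.$$
The parameters are $x$ and the other coordinates (4.5). We get $W^{-1}D=\alpha_1^{-1}\alpha_2$. The maps $W\alpha_1^{-1}$ and $D\alpha_2^{-1}$ glue to the required $D'$. This proves the claim.

\smallskip
Apply the claim for $j=1,\dots,m$, and require $|\mu(z_0)|<c^m\delta/2$. Near $z_0$ the cycle $D$ becomes a product of $m+1$ factors, and it remains to see that each is a boundary.

The first factor $D'(x,t_0,\dots,t_k)$ is defined on a whole polydisc in $t$. Read in the free coordinates of $Z_{k+1}$, it is a $(k+1)$-chain whose boundary is that factor. In each other factor, regard $a_J$ as a function of $(y,z,t_1,\dots,t_k)$, eliminating $t_0$ by the equation of $Z_k$. Then
$$\nor\Big(1+\sum m_J(t_0,\dots,t_k)\,a_J(y,z,t_1,\dots,t_k)\Big)$$
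is a $(k+1)$-chain with the required boundary. \qed

\section{From Soft Frames to Holomorphic Frames}

We consider two problems, and call their solutions \emph{sections}.
\begin{enumerate}
\item[(A)] Let $F$ be a Hermitian holomorphic bundle of rank $r$ on $X$, and let $\omega$ be a holomorphic frame of $\det F$. A section is a holomorphic frame $e:\O^r\to F$ over $X\cap B^\delta$, with $\det e=\omega$ and with $e$, $e^{-1}$ moderate. Here we put $k=-1$.
\item[(B)] Let $k\ge0$ and let $\gamma$ be a $(k-1)$-cycle on $B$. A section is a $k$-chain with boundary $\gamma$.
\end{enumerate}
In both problems, two sections differ by right multiplication by a $k$-cycle.

We introduce a second copy of $\C^N$, with variable $y$, which we view as $\R^{2N}\subset\C^{2N}$. If $\eta$ is a negative power of $2$, an \emph{$\eta$-cube} is a closed cube of the lattice $\eta\mathbb Z^{2N}$.

\st{(5.1) Definition:} A \emph{soft chain} on $B$ consists of such a margin $\eta$ and, for every $\eta$-cube $Q$ meeting $B^\eta$, a family of chains $\Phi_Q(y)$. The family is holomorphic and moderate for $y\in Q^\eta\subset\C^{2N}$ and $z\in Q^\eta\subset\C^N$. For $y\in Q\cap Q'$ we require $\Phi_Q(y)=\Phi_{Q'}(y)$ on the common domain. \emph{Soft sections} are defined in the same way.

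\medskip
We drop the index $Q$ and pass freely to finer lattices. An ordinary chain is a soft chain independent of $y$. Products and boundaries are taken for fixed $y$.

\st{(5.2) Theorem:} \emph{Let $B\subset\C^N$ be a block whose segments are vertical, and let $\Phi$ be a soft section on $B$ of problem (A) or (B). Then there are a section $\Gamma$ and a soft $(k+1)$-chain $\Psi$ on $B$ such that $\Phi=\Gamma\cdot\de\Psi$.}

\pf We use induction on the real dimension of $B$, for both problems and all $k$ at once.

\smallskip
\emph{A point.} Let $B=\{z_0\}$, and let $y_0$ be a nearest lattice point. Put $\Gamma=\Phi(y_0)$ and $D(y)=\Gamma^{-1}\Phi(y)$. This cycle is defined for $|z-z_0|<\eta/4$ and for $y$ in the union of the cubes at $y_0$. Take $y_0$ as the origin. For a real number $u$ put $u^+=\max(u,0)$ and $u^-=\min(u,0)$. In each real coordinate $u$ of $y$, the others being fixed, we have
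$$D(u)=D(u^+)\,D(0)^{-1}D(u^-).$$
Applying this in all coordinates writes $D(y)$ as a product of $3^{2N}$ factors $D_Q(\pi(y))^{\pm1}$. Each $\pi$ is a continuous map into one cube $Q$ at $y_0$, and restricts to a coordinate projection on every cube at $y_0$. By (4.4), $D_Q=\de\Gamma_Q$. We take for $\Psi$ the corresponding product of the factors $\Gamma_Q(\pi(y))^{\pm1}$.

\smallskip
\emph{The section in the inductive step.} Write $B=K\times L$, where $L$ is not a point. Let $\xi$ be the real part of the coordinate on $L$ if $L$ is a disc, and the imaginary part if $L$ is a segment. The theorem holds on all slices $B\cap\{\xi=c\}$, with a common margin. Cut $B$ by the slices $S_j=B\cap\{\xi=c_j\}$, where the $c_j$ are the multiples of a much smaller dyadic margin. Each slab $B_j$ lies within that smaller margin of one of its own slices. So $\Phi=\Gamma_j\,\de\Psi_j$ on $B_j$.

On $S_j$ we have
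$$\Gamma_j^{-1}\Gamma_{j+1}=\de(\Psi_j\Psi_{j+1}^{-1}).$$
The left side is an ordinary $k$-cycle. So $\Psi_j\Psi_{j+1}^{-1}$ is a soft section of problem (B) in degree $k+1$. By induction,
$$\Psi_j\Psi_{j+1}^{-1}=C_j\,\de\Theta_j,\qquad\de C_j=\Gamma_j^{-1}\Gamma_{j+1},$$
where $C_j$ is a $(k+1)$-chain and $\Theta_j$ is a soft $(k+2)$-chain on $S_j$.

Apply (3.1) in the free coordinates, after a rotation if $L$ is a segment. It gives $C_j=A_jA_{j+1}^{-1}$, with $(k+1)$-chains $A_j$ on $B_j$. The sections $\Gamma_j\,\de A_j$ glue to a section $\Gamma$ on $B$.

\smallskip
\emph{The soft chain in the inductive step.} On $B_j$ we have $\Phi=\Gamma\,\de(A_j^{-1}\Psi_j)$, and on $S_j$ we have
$$A_j^{-1}\Psi_j=A_{j+1}^{-1}\,\de\Theta_j\,\Psi_{j+1}.$$
Let $\chi(y)$ decrease linearly from $1$ to $0$ as $\xi(y)$ goes from $c_j$ to $c_j+\eta'$, and let it be constant on either side. We take the dyadic margin $\eta'$ so small that this layer of $B$ lies well inside the domain of the last identity. Let $\Theta_j^\chi$ be obtained from $\Theta_j$ by replacing the free coordinate $t_0$ by $\chi(y)t_0$. It is a soft chain, equal to $\Theta_j$ where $\chi=1$ and to $1$ where $\chi=0$.

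Define $\Psi=A_{j+1}^{-1}\,\de\Theta_j^\chi\,\Psi_{j+1}$ for $y$ in the $j$-th layer, and $\Psi=A_j^{-1}\Psi_j$ for $y$ in the rest of the $j$-th slab. These definitions match. Since $\de\de\Theta_j^\chi=1$, we have $\Phi=\Gamma\,\de\Psi$. \qed

\medskip
We now pass to the whole of $X$. Put $B_T=\{|z|\le T\}$. A \emph{soft frame of finite order} of $F$ is a continuous family $\Phi(y,z)$ of frames of $F_z$, defined for $y\in\C^N$ and $z\in X$ near $y$, with two properties. Its determinant $\omega(z)$ is independent of $y$. For every $T$ it restricts to a soft section of problem (A) on $B_T$, with exponent independent of $T$. No condition is imposed on the curvature of $F$.

\st{(5.3) Theorem:} \emph{If $F$ has a soft frame $\Phi$ of finite order, there is an isomorphism of finite order $e:\O^r\to F$. Over every compact set it is homotopic to $z\mapsto\Phi(z,z)$.}

\pf Put $T_1=2$ and $T_{\nu+1}=T_\nu^A$, with $A\ge2$ to be chosen. Write $B_\nu$ for $B_{T_\nu}$. By (5.2), $\Phi=\Gamma_\nu\,\de\Psi_\nu$ on $B_\nu$. Hence
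$$\Gamma_{\nu+1}^{-1}\Gamma_\nu=\de(\Psi_{\nu+1}\Psi_\nu^{-1})\quad\text{on }B_\nu.$$
Apply (5.2) to problem (B), with $k=0$ and $T=T_{\nu+1}$. It extends $\Gamma_{\nu+1}^{-1}\Gamma_\nu$ from $X$ to a moderate map $g_\nu:B_\nu\to G$. Its exponent, relative to $T_{\nu+1}$, is independent of $\nu$ and of $A$.

We construct polynomial maps $P_\nu:\C^N\to G$ with $|P_\nu|\le\exp T_{\nu+1}$ on $B_\nu^1$, starting from $P_1=1$. Given $P_\nu$, the exponent of $g_\nu P_\nu$ relative to $T_{\nu+1}$ is again independent of $\nu$ and $A$. By (2.6) there is a polynomial map $P_{\nu+1}$ with
$$|(g_\nu P_\nu)^{-1}P_{\nu+1}-1|\le e^{-T_{\nu+1}}\ \text{ on }B_\nu,\qquad|P_{\nu+1}|\le\exp T_{\nu+1}^b\ \text{ on }B_{\nu+1}^1.$$
Here $b$ is independent of $\nu$ and $A$. We take $A=\max(2,b)$, and the induction continues.

The frames $e_\nu=\Gamma_\nu P_\nu$ satisfy $|e_\nu^{-1}e_{\nu+1}-1|\le e^{-T_{\nu+1}}$ on $X\cap B_\nu$. So they converge to a holomorphic frame $e$ on $X$, and $|e^{\pm1}|\le\exp T_\nu^C$ on $X\cap B_\nu$. If $T_{\nu-1}<|z|\le T_\nu$, then $T_\nu\le|z|^A$. Hence $e$ and $e^{-1}$ have finite order.

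On $X\cap B_\nu$ we have $e_\nu(z)=\Phi(z,z)\Psi_\nu(z,z)^{-1}P_\nu(z)$. The last two factors extend continuously to the polydisc $B_\nu$, so they are null-homotopic. Since $e_\nu^{-1}e$ is close to $1$ there, the last assertion follows. \qed

\section{Topologically Trivial Bundles}

It remains to produce soft frames from the bound on the curvature. We first remove the assumption made in \S4.

\st{(6.1) Lemma:} \emph{Every smooth affine variety $X$ is an algebraic retract of a variety $\widetilde X=\{\mu=0\}$ as in \S4.}

\pf Let $\widetilde X$ be the total space of the normal bundle of $X$ in $\C^N$. It is affine, and it retracts onto the zero section. Its tangent bundle is algebraically trivial, because exact sequences of bundles split on affine varieties. So its conormal bundle in an affine embedding is stably trivial, and it becomes trivial after we add coordinates.

Let $I$ be the ideal of $\widetilde X$, and let $\mu_1,\dots,\mu_c\in I$ give a basis of $I/I^2$. By Nakayama's lemma there is $h\equiv1\bmod I$ with $hI\subset(\mu_1,\dots,\mu_c)$. With one more coordinate $w$, the equations $\mu_1=\dots=\mu_c=wh-1=0$ define $\widetilde X$. Their differentials are independent along it. \qed

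\medskip
Pull-back by a polynomial map preserves finite order, both for bundles and for morphisms. So we may construct isomorphisms on $\widetilde X$ and restrict them to $X$.

\st{(6.2) Lemma:} \emph{Let $E$ and $E'$ have finite order. Every continuous isomorphism $E\to E'$ is homotopic to a smooth unitary isomorphism $s$ with $|\nabla s|\le\zz^C$. Moreover, the identity of $X$ is homotopic to a map into a compact subset.}

\pf By smoothing and polar decomposition we may start from a smooth unitary isomorphism $s_0$. Let $\overline X$ be a smooth projective compactification whose boundary $D$ is a divisor with simple normal crossings. Let $h\le1$ be the squared norm of a section defining $D$, in a smooth metric. Then $2/h$ and $\zz$ are each bounded by a power of the other. The Euclidean metric and a smooth metric on $\overline X$ are comparable up to such powers.

In a small chart where $D=\{\zeta_1\cdots\zeta_l=0\}$, the real vector field
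$$v=\sum_{i\le l}\Big(\zeta_i\frac{\de}{\de\zeta_i}+\bar\zeta_i\frac{\de}{\de\bar\zeta_i}\Big)$$
is tangent to $D$ and satisfies $v(\log h)\ge1$. A partition of unity gives a smooth field $v$ on $\overline X$, tangent to $D$, with $v(\log h)\ge1$ on a set $\{0<h\le c\}$. Let $\varphi_t$ be its flow, and put $\tau=-\log h$. The map $\varphi(x)=\varphi_{\tau(x)}(x)$ is homotopic to the identity of $X$, and takes values in the compact set $\{h\ge c\}$.

Let $s(x)$ be the parallel transport of $s_0(\varphi(x))$ back along the path $\varphi_t(x)$, $0\le t\le\tau(x)$. It is unitary and homotopic to $s_0$. Along this path $h\ge\min(c,h(x))$, and $|d\varphi_t|\le e^{Ct}\le h(x)^{-C}$ in the metric of $\overline X$. The formula for the variation of parallel transport gives
$$|\nabla s|\le|d\varphi|\,|\nabla s_0|\circ\varphi+\int_0^\tau\big(|\Theta|\,|v|\big)\circ\varphi_t\;|d\varphi_t|\,dt,$$
where $\Theta$ is the curvature of $\mathrm{Hom}(E,E')$. Every term has polynomial growth. \qed

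\st{(6.3) Proposition:} \emph{Let $X$ be as in \S4, and let $s:E\to E'$ be as in (6.2). There is a family of isomorphisms $\Phi(y,z):E_z\to E'_z$ with the two properties of a soft frame of finite order, such that $\Phi(z,z)$ is homotopic to $s$.}

\pf We begin with the determinant. The $(0,1)$-form $(\deb\det s)/\det s$ is $\deb$-closed and has polynomial growth. The equations $\mu$ trivialize $K_X$ by an algebraic form, whose norm lies between $\zz^{-C}$ and $\zz^C$. Apply (1.4) with the weight $(1+\|z\|^2)^{-b}$, for large $b$, and then interior estimates on coordinate balls. We obtain a smooth function $u$ with $|u|\le\zz^C$ such that $\omega=e^u\det s$ is holomorphic.

Fix a small $\varepsilon>0$. By (1.5), applied to $\mathrm{Hom}(E,E')$, and by the bound on $\nabla s$, there is $C$ with the following property. For each $y\in\C^N$ there is a holomorphic morphism $g_y:E\to E'$ over $X\cap\{|z-y|<\langle y\rangle^{-C}\}$ with $|g_y-s|\le\varepsilon$.

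Next we construct a partition of unity. Let $\vartheta(y)$ be the product, over the real coordinates of $y$, of the even function which is $1$ on $[0,1]$, linear on $[1,2]$ and $0$ on $[2,\infty)$. Put $\vartheta_0=\vartheta$, and $\vartheta_\nu(y)=\vartheta(2^{-\nu}y)-\vartheta(2^{1-\nu}y)$ for $\nu\ge1$. Multiply $\vartheta_\nu$ by the multilinear hat functions of the lattice $2^{-A(\nu+1)}\mathbb Z^{2N}$, where $A$ is a large integer. We obtain a partition of unity $(\chi_a)$. For any $y_a\in\mathrm{supp}\,\chi_a$, this support has diameter at most $\frac12\langle y_a\rangle^{-C}$.

Near $B_T$, each $\chi_a$ is a polynomial of degree at most $4N$ on every $\eta$-cube $Q$, for some margin $\eta$. Only a bounded number of these polynomials are non-zero on $Q$. So their extensions to $Q^\eta\subset\C^{2N}$ have sum $1$, and $\sum|\chi_a|$ is bounded there in terms of $N$ alone. If $\varepsilon$ is small enough, then
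$$g(y,z)=\sum_a\chi_a(y)\,g_{y_a}(z)$$
satisfies $|s^{-1}g-1|\le1/2$, also for these complex $y$. Put
$$\Phi=\exp\Big(\frac{u-\mathrm{tr}\log(s^{-1}g)}r\Big)\,g.$$
The numerator is a continuous logarithm of the holomorphic function $\omega/\det g$, so it is holomorphic. We have $\det\Phi=\omega$ and $|\Phi^{\pm1}|\le\exp\zz^C$. The formula also shows that $\Phi(z,z)$ is homotopic to $s$. \qed

\st{(6.4) Proof of Theorem 1:} By (6.1) we may assume that $X$ is as in \S4. Apply (6.2) and (6.3) to the given continuous frame $\O^r\to E$. We get a soft frame of finite order. By (5.3) there is an isomorphism of finite order $e:\O^r\to E$, homotopic to the given frame over every compact set. By the last assertion of (6.2), the two frames are homotopic over $X$. \qed

\section{Stable Isomorphism and Cancellation}

In this section $X$ is again an arbitrary smooth affine variety of dimension $n$. A non-negative function on $X$ is \emph{not small} if it is bounded below by $\exp(-\zz^C)$ for some $C$. We need general position and division with estimates of this kind.

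\st{(7.1) Lemma:} \emph{Let $E$ have finite order and rank $r$.}
\begin{enumerate}
\item[(i)] \emph{There is a morphism $a:\O^{n+r}\to E$ of finite order whose least singular value is not small.}
\item[(ii)] \emph{Let $r>n$, and let $(s,f)$ be a section of finite order of $E\oplus\O$ whose norm is not small. There is a section $\tau$ of $E$ of finite order such that $|s+f\tau|$ is not small.}
\end{enumerate}

\pf Let $H$ be the Hilbert space of holomorphic sections of $E$ which are square integrable with the weight $\exp(-(1+\|z\|^2)^{b+1})$, for large $b$. In the frames (1.5), the elements of its unit ball and their first derivatives are bounded by $\exp\zz^C$.

Each unit vector of $E_x$ is the value at $x$ of an element of $H$ of norm at most $\exp\xx^C$. To see this, cut off a local section from (1.5). Then correct it by (1.4), using the weight $\|z-x\|^{-2n}\exp(-(1+\|z\|^2)^b)$.

Choose points $x_1,x_2,\dots$ of $X$, in order of increasing norm, such that every $x$ is within $\exp(-\xx^{C'})$ of one of them. We take $C'$ large, and we can arrange that $B_T$ contains a moderate number of these points. Choose $\tau_{\nu,1},\dots,\tau_{\nu,r}$ in the unit ball of $H$ whose values at $x_\nu$ are orthogonal and have length $\exp(-\langle x_\nu\rangle^C)$. Consider the random section
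$$\tau=\sum_{\nu,i}\nu^{-2}c_{\nu,i}\,\tau_{\nu,i},$$
where the $c_{\nu,i}$ are independent and uniformly distributed in the unit disc. Its norm in $H$ is at most $2r$. Given $x$, condition on all coefficients except those belonging to a nearby $x_\nu$. This shows that the law of $\tau(x)$ has density at most $\exp\xx^C$.

For (i), let $a$ consist of $n+r$ independent copies of $\tau$, and let $\phi$ be its least singular value. For (ii), put $\phi=|s+f\tau|$. In both cases
$$\mathrm{Prob}\,(\phi(x)\le\varepsilon)\le\varepsilon^{2n+2}\exp\xx^C,\qquad0<\varepsilon\le1.$$
In case (i), the event forces one row of an $r\times(n+r)$ matrix to lie within $O(\varepsilon)$ of the span of the others. This span has codimension at least $n+1$. In case (ii), either $|f(x)|\ge\exp(-\xx^C)$, and we use the density bound and $r\ge n+1$, or else $|s(x)|$ dominates and $\phi(x)\ge\exp(-\xx^C)$ for every choice of the coefficients.

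Computing $\phi$ in the frames (1.5) changes it by a bounded factor. In these frames it has a moderate Lipschitz constant on $X\cap B_T$. So we may test it on a net of $\varepsilon^{-2n}\exp T^C$ points, and
$$\mathrm{Prob}\,\Big(\min_{X\cap B_T}\phi\le\varepsilon\Big)\le\varepsilon^2\exp T^C.$$
Take $\varepsilon=\exp(-T^{C+1})$ and sum over the integers $T\ge2$. The sum is less than $1$, so $\phi$ is not small with positive probability. \qed

\st{(7.2) Lemma:} \emph{Let $f_1,\dots,f_p$ be sections of finite order of a line bundle $\Lambda$ of finite order, and suppose that $\|f\|$ is not small. There are sections $u_i$ of $\Lambda^{-1}$ of finite order with $\sum u_if_i=1$.}

\pf We use the following case of Skoda's theorem \cite{skoda}, see also \cite{demailly}. Let $L$ be a Hermitian line bundle on a Stein K\"ahler manifold with $i\Theta(L)\ge(n+1)\,i\Theta(\Lambda)$. Let $v$ be a holomorphic section of $K_X\otimes\Lambda\otimes L$ with $\int|v|^2\|f\|^{-2n-4}<\infty$. Then $v=\sum u_if_i$, where the $u_i$ are holomorphic sections of $K_X\otimes L$ and $\int\|u\|^2\|f\|^{-2n-2}<\infty$.

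Take $v=1$ and $L=K_X^{-1}\otimes\Lambda^{-1}$, with the weight $\exp(-(1+\|z\|^2)^b)$ for large $b$. The mean value inequality in the frames (1.5) shows that the $u_i$ have finite order. \qed

\medskip
Apply (7.2) to the maximal minors of the morphism $a$ in (7.1)(i). By Cramer's rule, $a$ has a right inverse $a'$ of finite order. Now let $s$ be a section of $E$ of finite order with $|s|$ not small. Then $|a's|$ is not small, and (7.2) gives a morphism $\beta:E\to\O$ of finite order with $\beta(s)=1$.

\st{(7.3) Proof of Theorem 2:} Put $p=n+r$. Let $a:\O^p\to E$ and $a'$ be as above, and give $E''=\ker a$ the induced metric. Then $E\oplus E''\simeq\O^p$ by an isomorphism of finite order.

Pull everything back to the variety $\widetilde X$ of (6.1). There (6.2) and (6.3) give a family $\Phi(y,z):E_z\to E'_z$. The map
$$\O^p\longrightarrow E'\oplus E'',\qquad v\longmapsto(\Phi av,\ v-a'av),$$
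has the inverse $(e',e'')\mapsto a'\Phi^{-1}e'+e''$, and its determinant is independent of $y$. So it is a soft frame of finite order. Apply (5.3) in rank $p$ and restrict to $X$. We get an isomorphism of finite order $E'\oplus E''\simeq\O^p$. Hence there are isomorphisms of finite order
$$E'\oplus\O^p\simeq E'\oplus E''\oplus E\simeq E\oplus\O^p.$$

It remains to cancel the trivial summands one at a time. It suffices to show that, if $E$ has rank greater than $n$, an isomorphism of finite order $E'\oplus\O\to E\oplus\O$ yields one from $E'$ to $E$.

Let $(s,f)$ be the image of $(0,1)$. Its norm is not small. By (7.1)(ii) we find $\tau$ such that the norm of $s'=s+f\tau$ is not small. Choose $\beta$ of finite order with $\beta(s')=1$. Compose the given isomorphism successively with the automorphisms
$$(v,c)\mapsto(v+c\tau,\,c),\qquad(v,c)\mapsto(v,\,c+(1-f)\beta(v)),\qquad(v,c)\mapsto(v-cs',\,c)$$
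of $E\oplus\O$. They have finite order, as do their inverses. They carry $(s,f)$ to $(s',f)$, then to $(s',1)$, then to $(0,1)$. The composite therefore fixes the summand $\O$, and induces an isomorphism of finite order $E'\to E$ between the quotients. \qed

\section*{List of Notations}

\begin{tabular}{rl}
$X$ & smooth affine variety of dimension $n$ in $\C^N$\\
$\zz$ & the weight $2+|z|$\\
$G$, $\nor$ & the group $SL_r(\C)$ and the normalization $A\mapsto(\det A)^{-1/r}A$\\
$T$, $M$ & size parameter and accuracy parameter, cf. (1.1)\\
$\approx$ & equality up to a moderate multiple of $e^{-M}$\\
$K^\delta$ & open $\delta$-neighbourhood of $K$\\
$B_T$ & closed polydisc of radius $T$ in $\C^N$\\
$\mu$ & equations of $X$ in \S4 and \S5\\
$Z_k$, $\de$ & the variety $t_0+\dots+t_k=\mu(z)$, and restriction to $t_k=0$\\
$\widehat H$, $\Pi_jH$ & operations on homotopies, cf. (4.2) and (4.3)\\
$y$ & real parameter of a soft chain or section, cf. (5.1)
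\end{tabular}

\end{document}
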